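\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\kb}{\bar k}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}

\title{Reconstruction of affine varieties over finite fields\\
from coverings with bounded ramification}
\author{Claude}
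\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth affine variety of any dimension over a finite field is shown to be
determined, as a scheme, by its fundamental group with one sufficiently large
modulus. The required size of the modulus is explicit. As an application, we
prove that the variety is determined, among varieties of the same
characteristic with large modulus, by a finite list of finite Galois groups.
\end{abstract}

\section{Introduction}

A theorem of Tamagawa \cite{Tam} says that an affine hyperbolic curve over a
finite field can be recovered from its tame fundamental group. This is the
case of finite fields of Grothendieck's anabelian conjecture for affine
curves. Every connected affine scheme in characteristic $p$ is a $K(\pi,1)$
by Achinger \cite{Ach}, so it is natural to ask which fundamental group
determines an affine variety of higher dimension.

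Neither of the two classical groups does. The tame fundamental group of
$\bA^d$ is $\widehat{\bZ}$ for every $d$. The full \'etale fundamental group
is invariant under universal homeomorphisms. For instance, it cannot
distinguish the square $C\times C$ of a curve from its partial Frobenius twist
$C\times C^{(p)}$.

We show that a group lying between these two does determine the variety. For a
smooth closed subvariety $X\subset\bA^N$ and an integer $n\ge1$, let
$\pi_1(X,n)$ classify the \'etale coverings whose ramification breaks, on every
curve, are at most $n$ times the multiplicity of the hyperplane at infinity
(Def.~\ref{def:pi}). It is a fundamental group with modulus of the kind
introduced by Harada and Hiranouchi \cite{HH}. We write $\deg X$ for the degree
of the projective closure of $X$.

\begin{main}[Th.~\ref{thm:main}]
Let $X$ and $Y$ be smooth, geometrically connected closed subvarieties of
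affine spaces over finite fields, both of positive dimension. Let
$n_X\ge20(\deg X)^2$ and $n_Y\ge20(\deg Y)^2$. If the profinite groups
$\pi_1(X,n_X)$ and $\pi_1(Y,n_Y)$ are isomorphic, then $X$ and $Y$ are
isomorphic as schemes.
\end{main}

Nothing is assumed about the dimensions, the ground fields or the
singularities at infinity. The isomorphism of groups is not required to
respect any additional structure.

Unlike $\pi_1(X)$, the group $\pi_1(X,n)$ is \emph{small}: it has finitely many
open subgroups of each index. In Section~\ref{sec:finite} we use this to
replace the profinite group by a finite amount of data.

\begin{main}[Th.~\ref{thm:finite}]
For $(X,n_X)$ as above there is an integer $B$ with the following property.
If $(Y,n_Y)$ is as above, has the same characteristic, and the same finite
groups of order at most $B$ occur as quotients of $\pi_1(X,n_X)$ and of
$\pi_1(Y,n_Y)$, then $X\simeq Y$.
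\end{main}

The proof of the first theorem has three steps. In Section~\ref{sec:pencils} we
recognize the fibrations over curves in the group. For this we prove a version
over finite fields (Th.~\ref{thm:SB}) of the theorem of Siu and Beauville
\cite{Siu}, \cite{Cat}. Mochizuki's anabelian theorem for proper curves
\cite{Moc} then transports each function of moderate degree from $X$ to $Y$, up
to a power of Frobenius. In Section~\ref{sec:rec}, Artin--Schreier coverings
show that the transport respects sums and products. Finally, the bound on the
ramification limits the degrees of the resulting morphisms, and this excludes
inseparability.

For curves, Sa\"idi and Tamagawa \cite{ST} proved a geometrically
prime-to-$p$ version of the results of \cite{Tam} and \cite{Moc}. In higher
dimension, Pop \cite{Pop} recovers function fields up to perfection from their
absolute Galois groups, and Schmidt and Stix \cite{SS} construct anabelian
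neighbourhoods in characteristic $0$. We know no earlier reconstruction of
general affine varieties from coverings with bounded ramification. The idea of
assembling a function field from its one-dimensional subfields is familiar
from birational anabelian geometry (cf.~\cite{BT}). The recognition of
Frobenius through determinants, and of unramified coverings through the
Hurwitz formula, follows \cite{Tam}. The use of isogenies to make a
polarization small in Theorem~\ref{thm:SB} is a variant of a device of Pardini
\cite{Par}.

In what follows, an \emph{embedded variety} is a smooth, geometrically connected
closed subvariety of positive dimension of an affine space over a finite field.
We denote by $F$ the $p$-th power map, by $\wp$ the map $y\mapsto y^p-y$, and by
$E^{\perf}$ the perfect closure of a field $E$. Homomorphisms of profinite
groups are continuous.

\section{Fundamental groups with modulus}
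\label{sec:modulus}

In this section we define $\pi_1(X,n)$ and relate its Artin--Schreier quotients
to the degrees of functions. Fix an embedded variety $X\subset\bA^N_k$ of
dimension $d$ and degree $\delta$, with coordinates $t_1,\dots,t_N$ and function
field $K$. Let $\Xb$ be the normalization of its projective closure, and $H$ the
pull-back to $\Xb$ of the hyperplane at infinity. Put
$$
R=\cO(X_{\kb}),\qquad R(s)=H^0(\Xb_{\kb},\cO(sH))\subset R\qquad(s\ge0).
$$
A \emph{branch} is a pair $(C,x)$, where $C\subset X_{\kb}$ is an integral closed
curve and $x$ is a point at infinity of its smooth projective model. We put
$h_x=\max_i(-\ord_x t_i)$, which is the multiplicity of $H$ at $x$. Let $G_x$ be
the absolute Galois group of the completion of $\kb(C)$ at $x$, and $G_x^u$ its
ramification subgroups in the upper numbering.

\begin{definition}[cf.~\cite{HH}, Sect.~3]
\label{def:pi}
For $n\ge1$, the group $\Pi=\pi_1(X,n)$ is the quotient of $\pi_1(X)$ by the
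closed normal subgroup generated by the images of $G_x^u$, for all branches
$(C,x)$ and all $u>nh_x$.
\end{definition}

We write $\Pi=\Gal(\Kt/K)$ and $\Delta=\Gal(\Kt/K\kb)$. For a connected covering
$X'$, the symbol $X'_{\kb}$ means the base change over the constant field of $X'$.

\begin{lemma}
\label{lem:closure}
Let $X'\to X$ correspond to an open subgroup $\Pi'\subset\Pi$.

\noindent
{\rm(i)} For $\ell\ne p$ we have
$\Hom(\Pi'\cap\Delta,\bQ_\ell)=H^1(X'_{\kb},\bQ_\ell)$.

\noindent
{\rm(ii)} For every morphism from $X'$ to a smooth projective curve $C$, the map
$\pi_1(X')\to\pi_1(C)$ factors through $\Pi'$.
\end{lemma}

\begin{proof}
The kernel of $\pi_1(X')\to\Pi'$ is generated by conjugates of images of the
groups $G_x^u$. These are pro-$p$ groups, which gives (i). Each of them lies in
the image of the absolute Galois group of a field $E\simeq\kb((z))$ under an
$E$-point of $X'$. The induced $E$-point of $C$ extends to $\kb[[z]]$, whose
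spectrum is simply connected. This gives (ii).
\end{proof}

Let $\Omega$ be an algebraically closed field of characteristic $p$. For
$w=\sum_\nu a_\nu z^{-\nu}\in\Omega((z))^{\perf}$ and a positive integer $m$ prime
to $p$, put
$$
\lambda_m(w)=\sum_{j\in\bZ}(a_{mp^j})^{p^{-j}}.
$$
The sum is finite, and $\lambda_m$ is additive and vanishes on the image of $\wp$.
If $w\in\Omega((z))$, then $w\equiv\sum_m\lambda_m(w)z^{-m}$ modulo that image.
Hence the ramification break of $y^p-y=w$ is the largest $m$ with
$\lambda_m(w)\ne0$, and the covering is trivial if there is no such $m$.

Two embeddings $\tau,\tau':\kb\to\Omega$ are called \emph{equivalent} if
$\tau'=F^j\tau$ for some $j\in\bZ$. Such an integer $j$ is unique.

\begin{lemma}
\label{lem:laurent}
Let $\tau_1,\dots,\tau_s:\kb\to\Omega$ be pairwise inequivalent embeddings, and
$w_1,\dots,w_s\in\Omega((z))^{\perf}$. If $\lambda_m(\sum_i\tau_i(c)w_i)=0$ for all
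$c\in\kb$, then no $w_i$ has a term $z^{-mp^j}$ with $j\in\bZ$. In particular, if
$\sum_i\tau_i(c)w_i$ lies in the image of $\wp$ for all $c$, then no $w_i$ has a pole.
\end{lemma}

\begin{proof}
The hypothesis is a linear relation among the distinct characters $F^{-j}\tau_i$
of $\kb^\times$. Its coefficients vanish by the independence of characters.
\end{proof}

\begin{definition}
An element $w\in(K\kb)^{\perf}$ is \emph{admissible} if
$cw\in\wp(\Kt^{\perf})$ for all $c\in\kb$.
\end{definition}

This condition is invariant under $F^{\pm1}$. For an admissible $w\in K\kb$, the
roots of $y^p-y=cw$ are separable over $K$, so they lie in $\Kt$.

\begin{lemma}
\label{lem:adm}
{\rm(i)} Every element of $R(n)$ is admissible.

\noindent
{\rm(ii)} If $w\in K\kb$ is admissible, then $w\in R$, and
$\ord_x(dw|_C)\ge-nh_x-1$ for every branch $(C,x)$.
\end{lemma}

\begin{proof}
(i) For $w\in R(n)$, the covering $y^p-y=cw$ of $X_{\kb}$ is \'etale. Its break at a
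branch is at most the order of the pole of $w$, hence at most $nh_x$.

(ii) A prime divisor on $X_{\kb}$ with uniformizer $z$ gives an embedding
$K\kb\to\Omega((z))$, where $\Omega$ is an algebraic closure of its residue field.
The embedding extends to $\Kt$, since $\Kt$ is unramified along the divisor. By
Lemma~\ref{lem:laurent}, $w$ has no pole there. Thus $w\in R$. At a branch we have
$\lambda_m(cw)=0$ for all $c$ and all $m>nh_x$ prime to $p$. By the same lemma, $w$
has no term $z^{-m}$ for these $m$.
\end{proof}

By a \emph{general section} we mean the intersection of $X_{\kb}$ with $d-1$
general hyperplanes. It is an integral curve of degree $\delta$. Let $W\subset R$
be a finite-dimensional subspace containing $1$. We define $\deg W$ to be the
number of poles, with multiplicity, of a general element of $W$ on a general
section. Equivalently, take a projective model of $X_{\kb}$ over $\Xb_{\kb}$ on
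which $W$ defines a linear system without base points, of class $M$. Then
$\deg W=M\cdot H^{d-1}$.

\begin{lemma}
\label{lem:degree}
{\rm(i)} We have $W\subset R(\deg W)$.

\noindent
{\rm(ii)} Let $i\ge2$ be prime to $p$. Assume that $w^i$ is admissible for every
$w\in W$, and that some element of $W$ is not a $p$-th power. Then
$$
1\le\deg W\le\frac{n\delta+\delta^2}{i-1}.
$$
\end{lemma}

\begin{proof}
(i) Let $w\in W$ have a pole of order $\nu$ along a component $E$ of $H_{\kb}$. The
closure of a general section meets $E$ at a smooth point of $\Xb_{\kb}$ which lies
on no other component of the divisor of $w$. So $w$ has at least $\nu$ poles on
this section, and $\nu\le\deg W$.

(ii) Take a general section $C$ and a general $w\in W$. Then $dw|_C\ne0$, and in
particular $\deg W\ge1$. The numbers $\nu_x=-\ord_xw$ at the branches of $C$ are
non-negative, and their sum is $\deg W$. Lemma~\ref{lem:adm} applied to $w^i$ gives
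$$
\ord_x(dw|_C)\ge(i-1)\nu_x-nh_x-1.
$$
The form $dw|_C$ is regular at the other points. Since $\sum_xh_x=\delta$ and
$h_x\ge1$, the geometric genus $g$ of $C$ satisfies
$2g-2\ge(i-1)\deg W-n\delta-\delta$. A birational plane projection gives
$2g-2\le\delta(\delta-3)$, and the assertion follows.
\end{proof}

We also need two classical bounds for equations.

\begin{lemma}
\label{lem:eq}
{\rm(i)} The variety $X_{\kb}$ is the zero set of polynomials of degree at most
$\delta$.

\noindent
{\rm(ii)} For $w\in R(s)$ there are polynomials $P,Q$ in the $t_i$, of degree at
most $s+\delta-1$, such that $Qw=P$ and $Q\ne0$ in $R$.
\end{lemma}

\begin{proof}
We may assume $X\ne\bA^N$. For a point outside $X$, a general linear projection to
$\bA^{d+1}$ maps $X$ onto a hypersurface of degree at most $\delta$ which misses the
image of the point. This proves (i).

A general projection also maps $\Xb_{\kb}$ finitely and birationally onto a
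hypersurface $\Phi(u_0,\dots,u_d,v)=0$, where $\Phi$ is homogeneous of degree
$\delta$, and monic and separable in $v$. The graded ring $S=\bigoplus_sR(s)$ is
integral over $\kb[u_0,\dots,u_d]$ and has the same fraction field as
$S_0=\kb[u,v]/(\Phi)$. Euler's formula for the dual of a power basis
(\cite{Ser}, Chap.~III, Sect.~6) gives $(\partial\Phi/\partial v)S\subset S_0$. Taking
$Q=\partial\Phi/\partial v$ and dehomogenizing, we obtain (ii).
\end{proof}

\section{Pencils}
\label{sec:pencils}

The purpose of this section is to match the fibrations over curves on two
varieties with isomorphic groups (Prop.~\ref{prop:match}). We begin by recalling
the structure of the first cohomology group. Let $U$ be a smooth, geometrically
connected, quasi-projective variety over $k=\bF_q$, and $A=\Alb(U)$ its (abelian)
Albanese variety. For $\ell\ne p$ there is an exact sequence of Galois modules
\begin{equation}
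\label{eq:weights}
0\to H^1(A_{\kb},\bQ_\ell)\to H^1(U_{\kb},\bQ_\ell)\to
\Lambda\otimes\bQ_\ell(-1)\to0.
\end{equation}
Here $\Lambda$ is the group of Weil divisors on a normal projective
compactification of $U_{\kb}$ which are supported at infinity and algebraically
equivalent to zero. The sequence follows from Kummer theory, because the Weil
divisor class group of the compactification is an extension of a finitely
generated group by $A^\vee(\kb)$ (\cite{Lang}, Chaps.~IV and VI; \cite{LN}). The
Frobenius eigenvalues have absolute value $q^{1/2}$ on the left and $q$ on the right.
The determinant on the middle term is $\pm q^{\dim A+\operatorname{rank}\Lambda}$.

We shall use Weil's theorem that a rational map from a smooth variety to an abelian
variety, and hence to a smooth projective curve of positive genus, is a morphism.

\begin{theorem}
\label{thm:SB}
Let $U$ be as above, and $C$ a smooth, projective, geometrically connected curve of
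genus $g\ge2$ over $k$. Let $\rho:\pi_1(U)\to\pi_1(C)$ be a surjection over
$\Gal(\kb/k)$, and let $\ell\ne p$. Then there is a dominant morphism
$b:U_{\kb}\to B$ to a smooth projective curve such that
$$
\rho^*H^1(C_{\kb},\bQ_\ell)\subset b^*H^1(B,\bQ_\ell).
$$
\end{theorem}

\begin{proof}
We may enlarge $k$, so let $U\to A$ be an Albanese map over $k$. Let $J$ be the
Jacobian of $C$. The map $\pi_1(U_{\kb})\to T_\ell A$ is surjective by the universal
property of $A$. By the weights in \eqref{eq:weights}, $\rho$ induces a
Galois-equivariant surjection $\phi:T_\ell A\to T_\ell J$. Tate's theorem \cite{Tate}
gives $\phi\in\Hom(A,J)\otimes\bZ_\ell$. Thus we can write
$$
\phi=a_1\psi_1+\dots+a_r\psi_r,\qquad\psi_i\in\Hom(A,J),
$$
with $a_1,\dots,a_r\in\bZ_\ell$ linearly independent over $\bQ$. From now on we work
over $\kb$. Put $\psi=(\psi_i):A\to J^r$. The image of $U$ under $\psi$ is not a point,
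as $\phi\ne0$. If it is a curve, we can take for $B$ its smooth projective model. So
assume that the image has dimension at least $2$.

Let $A_\nu\to A$ be the \'etale isogeny of degree $D_\nu=\ell^{2g\nu}$ with
$T_\ell A_\nu=\phi^{-1}(\ell^\nu T_\ell J)$, and put $U_\nu=U\times_AA_\nu$. This is the
connected covering which corresponds under $\rho$ to the covering $C_\nu\to C$ with
group $J[\ell^\nu]$. The injection $H^1(C_\nu,\bQ_\ell)\to H^1(U_\nu,\bQ_\ell)$ commutes
with a power of Frobenius. Hence \eqref{eq:weights} gives
$\dim\Alb(U_\nu)\ge g(C_\nu)\ge1+D_\nu$.

By de Jong \cite{dJ}, there is a connected smooth projective variety $Z$ with a
dominant rational map to $U$. Let $S\subset Z$ be a smooth surface cut out by general
very ample divisors. Its image in $J^r$ has dimension $2$. Let $Z_\nu$ be a connected
component of $Z\times_AA_\nu$, and $S_\nu$ the inverse image of $S$ in it. The variety
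$Z_\nu$ dominates $U_\nu$. By the weak Lefschetz theorem, $S_\nu$ is connected and
\begin{equation}
\label{eq:lower}
\dim\Alb(S_\nu)\ge\dim\Alb(Z_\nu)\ge1+D_\nu.
\end{equation}

We now construct a curve of small genus on $S_\nu$. Write $a=(a_i)$, and put
$$
\Lambda_\nu=\{v\in\ell^{-\nu}\bZ^r\mid\ell^\nu v\in\bZ_\ell\,a+\ell^\nu\bZ_\ell^r\}.
$$
For $v\in\Lambda_\nu$, the element $\psi_v=\sum v_i\psi_i$ maps $T_\ell A_\nu$ into
$T_\ell J$, and therefore defines a homomorphism $A_\nu\to J$. The lattices
$\Lambda_\nu$ increase with $\nu$ and contain $\bZ^r$. A character of $\mathbb{R}^r$
which is trivial on all of them is given by some $m\in\bZ^r$ with $\sum m_ia_i=0$, so
it is trivial. Hence their union is dense in $\mathbb{R}^r$.

Let $\Theta$ be a very ample divisor on $J$. The numerical class $\mu(v)$ of
$\psi_v^*\Theta$ on $S$ is a quadratic function of $v\in\bQ^r$. By density, for some
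$\nu$ there are linearly independent $v_1,\dots,v_r\in\Lambda_\nu$ so small that
$\mu=\sum_i\mu(v_i)$ satisfies
$$
\mu^2+|K_S\cdot\mu|<2.
$$
The morphism $(\psi_{v_i}):S_\nu\to J^r$ differs from $\psi$ by a quasi-isogeny of
$J^r$, so its image has dimension $2$. Embed $J^r$ by the sum of the pull-backs of
$\Theta$. By Bertini's irreducibility theorem (\cite{Jou}, Th.~6.10), the pull-back of
a general hyperplane to $S_\nu$ is $e\Gamma$, with $\Gamma$ an integral curve and
$e\ge1$. Its numerical class is the pull-back of $\mu$. As $S_\nu\to S$ is \'etale of
degree at most $D_\nu$, the adjunction formula gives
$$
2p_a(\Gamma)-2\le D_\nu(\mu^2+|K_S\cdot\mu|)<2D_\nu.
$$
We have $\Gamma^2>0$. By the Hodge index theorem, no non-constant morphism from
$S_\nu$ to an abelian variety contracts $\Gamma$. So $\Gamma$ generates $\Alb(S_\nu)$,
and $\dim\Alb(S_\nu)\le p_a(\Gamma)<1+D_\nu$. This contradicts \eqref{eq:lower}.
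\end{proof}

We return to the notation of Section~\ref{sec:modulus}.

\begin{definition}
A \emph{pencil} is a subfield $L\subset\Kt$ of transcendence degree $1$ over $\kb$,
algebraically closed in $\Kt$, which contains the function field of a curve of genus
at least $2$. We write $\Pi_L$ for its stabilizer in $\Pi$, and $N_L$ for the subgroup
which fixes it pointwise.
\end{definition}

A pencil is the algebraic closure in $\Kt$ of any one of its non-constant elements.
Hence $\Pi_L$ is open, and two distinct pencils meet in $\kb$. For an open subgroup
$V\subset\Pi_L$, the extension $L/L^V$ is Galois with group $V/(V\cap N_L)$.

\begin{lemma}
\label{lem:Lg}
For a non-constant $g\in R(\lfloor n/3\rfloor)$, the algebraic closure $L_g$ of
$\kb(g)$ in $\Kt$ is a pencil.
\end{lemma}

\begin{proof}
Choose $e\in\{2,3\}$ prime to $p$. By Lemma~\ref{lem:adm}, $L_g$ contains the roots of
$y^p-y=cg^e$ for all $c\in\bF_{p^2}$. They generate the function field of the curve
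$y^{p^2}-y=g^e$, whose genus is $(p^2-1)(e-1)/2\ge2$.
\end{proof}

For the rest of this section, $X$ and $Y$ are embedded varieties, $n_X,n_Y\ge3$, and
$$
\alpha:\Pi_Y=\pi_1(Y,n_Y)\longrightarrow\Pi_X=\pi_1(X,n_X)
$$
is an isomorphism. Subscripts indicate the variety to which an object belongs.

\begin{lemma}
\label{lem:frob}
We have $\alpha(\Delta_Y)=\Delta_X$ and $\#k_X=\#k_Y$. The induced isomorphism
$\Gal(\kb_Y/k_Y)\to\Gal(\kb_X/k_X)$ preserves Frobenius.
\end{lemma}

\begin{proof}
Let $\chi:\Pi_X\to\bZ_\ell$ be a character, where $\ell$ is any prime. On the
normalization of an integral curve in $X$ it has bounded conductor. Ray class groups of
degree zero are finite, so $\chi$ comes from the constant field on this curve. Hence
$\chi(\mathrm{Frob}_x)/\deg x$ is constant on the closed points of the curve. Any two
closed points of $X$ lie on an integral curve. By the Chebotarev theorem, $\chi$ is a
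multiple of the degree map. Thus $\Delta_X$ is the intersection of the kernels of all
such $\chi$. The same holds for $Y$, which proves the first assertion.

Now $\alpha$ sends Frobenius to the $u$-th power of Frobenius for some
$u\in\widehat{\bZ}^\times$. By Lemma~\ref{lem:Lg}, some open subgroup of $\Pi_X$ gives a
covering $X'$ with $\Alb(X')\ne0$. Let $Y'$ be the corresponding covering of $Y$. Their
constant fields have the same degree over $k_X$ and $k_Y$ respectively. By
Lemma~\ref{lem:closure}, $\alpha$ identifies their geometric cohomology groups
$H^1(\,\cdot\,,\bQ_\ell)$ for almost all $\ell$. The squares of the Frobenius determinants
are integers $\xi,\eta>1$ independent of $\ell$, and $\eta=\xi^u$ in $\bZ_\ell^\times$.

An integer which is a power of $\xi$ modulo almost every prime is a power of $\xi$
(Schinzel \cite{Sch}). So $\eta=\xi^j$ for an integer $j>0$. By Zsigmondy's theorem,
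every large integer is the order of $\xi$ modulo some prime, and it follows that $u=j$.
Since $u$ is a unit, $u=1$. The Frobenius eigenvalues of $X'$ and $Y'$ therefore agree.
An eigenvalue of weight $1$ for $X'$ has weight $1$ or $2$ for $Y'$, so
$\#k_X\ge\#k_Y$. Equality follows by symmetry.
\end{proof}

We quote the anabelian theorem for proper curves in terms of fields.

\begin{theorem}[Mochizuki \cite{Moc}, Sect.~3]
\label{thm:moc}
For $i=1,2$, let $C_i$ be a smooth, projective, geometrically connected curve of genus
at least $2$ over a finite field. Let $E_i$ be the maximal unramified extension of its
function field. For every isomorphism $\beta:\pi_1(C_2)\to\pi_1(C_1)$ there is a unique
field isomorphism $\theta:E_1\to E_2$ such that
$\sigma\circ\theta=\theta\circ\beta(\sigma)$ for all $\sigma\in\pi_1(C_2)$.
\end{theorem}

\begin{proposition}
\label{prop:match}
The isomorphism $\alpha$ determines a bijection $L\mapsto M$ from the pencils of $X$ to
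those of $Y$, with $\alpha(\Pi_M)=\Pi_L$. It also determines field isomorphisms
$\theta_L:L\to M$ such that
$$
\sigma\circ\theta_L=\theta_L\circ\alpha(\sigma)\qquad(\sigma\in\Pi_M).
$$
The isomorphisms attached to $\alpha^{-1}$ are the $\theta_L^{-1}$.
\end{proposition}

\begin{proof}
Fix $\ell\ne p$. For each of the two varieties put
$\cH=\varinjlim\Hom(\Delta',\bQ_\ell)$, where $\Delta'$ runs through the open subgroups of
$\Delta$. The transition maps are injective, and $\Pi$ acts on $\cH$. By
Lemma~\ref{lem:frob}, $\alpha$ induces an equivariant isomorphism
$\alpha^*:\cH_X\to\cH_Y$. For a pencil $L$, let $\cH_L\subset\cH$ be the union of the
groups $H^1(B,\bQ_\ell)$, over the smooth projective curves $B$ with $\kb(B)\subset L$.
If $L\ne L'$, then a suitable covering dominates the product of any two curves $B,B'$
belonging to them. Hence $\cH_L\cap\cH_{L'}=0$.

Let $L$ be a pencil of $X$. Take a finite subextension $K'$ of $\Kt_X/K_X$ so large that
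$L\cap K'$ is the function field of a smooth projective curve $C$ of genus at least $2$.
Let $X'$ and $Y'$ be the associated coverings. The map $\pi_1(X')\to\pi_1(C)$ is
surjective, because $L\cap K'$ is algebraically closed in $K'$. By
Lemmas~\ref{lem:closure} and \ref{lem:frob}, $\alpha$ turns it into a surjection
$\pi_1(Y')\to\pi_1(C)$ to which Theorem~\ref{thm:SB} applies. So
$\alpha^*H^1(C_{\kb},\bQ_\ell)\subset\cH_M$ for a pencil $M$ of $Y$. This pencil is unique
and does not change when $K'$ grows. Thus $\alpha^*\cH_L\subset\cH_M$. In the same way
$\cH_M\subset\alpha^*\cH_{L'}$ for a pencil $L'$ of $X$, and necessarily $L'=L$. We obtain
a bijection characterized by $\alpha^*\cH_L=\cH_M$.

The group $\Pi_L$ is the stabilizer of $\cH_L$. Automorphisms of a curve of genus at least
$2$ act faithfully on its first cohomology, so $N_L$ is the kernel of the action of
$\Pi_L\cap\Delta$ on $\cH_L$. Hence $\alpha(\Pi_M)=\Pi_L$ and $\alpha(N_M)=N_L$.

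For an open subgroup $V$ with $N_L\subset V\subset\Pi_L$, let $C_V$ be the smooth
projective curve with function field $L^V$. Its genus $g_V$ is half the dimension of the
space of $(V\cap\Delta)$-invariants in $\cH_L$. By the Hurwitz formula, $C_{V'}\to C_V$ is
\'etale if and only if
$$
g_{V'}-1=(V\cap\Delta:V'\cap\Delta)(g_V-1).
$$
Assume $g_V\ge2$. By Lemma~\ref{lem:closure}~(ii), $L$ contains the maximal unramified
extension $E_V$ of $L^V$. The criterion above therefore shows that $\alpha$ induces an
isomorphism $\pi_1(C_{\alpha^{-1}V})\to\pi_1(C_V)$. Theorem~\ref{thm:moc} gives
$\theta_V:E_V\to E_{\alpha^{-1}V}$. If $V$ is normal in $\Pi_L$, the uniqueness in that
theorem shows that $\theta_V$ is equivariant for all of $\Pi_M$. It then shows that
$\theta_{V'}$ extends $\theta_V$ for normal $V'\subset V$. The union of these maps is
$\theta_L$. The construction is symmetric in $X$ and $Y$, which gives the last assertion.
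\end{proof}

\section{Reconstruction of affine varieties}
\label{sec:rec}

In this section we glue the maps $\theta_L$ to a morphism of varieties, and show that it
is an isomorphism. Keep $\alpha:\Pi_Y\to\Pi_X$ as above. Assume $n_X\ge6\delta_X$, and put
$r=\lfloor n_X/6\rfloor$. We consider the pencils $L_g$ for non-constant $g\in R_X(2r)$.
By a \emph{twist} of $\theta_{L_g}$ we mean an embedding
$F^j\theta_{L_g}:L_g\to\Kt_Y^{\perf}$ with $j\in\bZ$. A twist is again equivariant.

Twists send admissible elements of $L_g\cap K_X\kb_X$ to admissible elements. Indeed,
such an element $w$ is fixed by $\Delta_X\subset\Pi_{L_g}$, so its image is fixed by
$\Delta_Y$. Moreover, the roots of $y^p-y=cw$ lie in $L_g$, and the twist can be applied
to them.

\begin{lemma}
\label{lem:add}
{\rm(i)} The restrictions $\theta_{L_g}|_{\kb_X}$ are all equivalent.

\noindent
{\rm(ii)} Let $\tau:\kb_X\to\kb_Y$ belong to their class. Let $\theta$ be the map on
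$\bigcup_gL_g$ whose restriction to $L_g$ is the twist of $\theta_{L_g}$ extending $\tau$.
If $w_i\in R_X(n_X)\cap L_{g_i}$ and $\sum_iw_i=0$, then $\sum_i\theta(w_i)=0$.
\end{lemma}

\begin{proof}
Consider a relation $\sum_iw_i=0$ as in (ii), and arbitrary twists $\theta_i$ of
$\theta_{L_{g_i}}$. Let $k'\supset k_X$ be a finite field over which all $w_i$ and $g_i$
are defined. Let $k''\subset\kb_Y$ be the field with the same number of elements. We claim
that
\begin{equation}
\label{eq:AS}
\sum_i\theta_i(c)\theta_i(w_i)\in\wp\bigl((K_Yk'')^{\perf}\bigr)\qquad(c\in k').
\end{equation}
Choose $y_i\in L_{g_i}$ with $\wp(y_i)=cw_i$. Then $\sum_iy_i\in\bF_p$. Let
$\sigma\in\Pi_Y$ act trivially on $k''$. By Lemma~\ref{lem:frob}, $\alpha(\sigma)$ acts
trivially on $K_Xk'$. So it preserves each $L_{g_i}$, and
$\alpha(\sigma)y_i=y_i+\epsilon_i$ with $\epsilon_i\in\bF_p$ and $\sum_i\epsilon_i=0$. By
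equivariance, $\sigma$ fixes $\sum_i\theta_i(y_i)$. This proves \eqref{eq:AS}.

Every non-constant element of $(K_Y\kb_Y)^{\perf}$ has a pole at some divisorial valuation.
Since $k'$ can be enlarged, Lemma~\ref{lem:laurent} applies to \eqref{eq:AS} at every such
valuation.

(i) Let $g_1,g_2\in R_X(2r)$ be non-constant, and put $g_3=-g_1-g_2$. If $g_3$ is constant,
then $L_{g_1}=L_{g_2}$. Otherwise take $w_i=g_i$, and choose the twists so that any two of
them with equivalent restrictions to $\kb_X$ have equal restrictions. If the three
restrictions are not all equivalent, one of them is equivalent to neither of the others.
For this index, Lemma~\ref{lem:laurent} shows that $\theta_i(g_i)$ is constant, which is
absurd.

(ii) Put $w=\sum_i\theta(w_i)$. By \eqref{eq:AS} and Lemma~\ref{lem:laurent}, $w$ is
constant. The field $k''$ is algebraically closed in $(K_Yk'')^{\perf}$. Hence $w\in k''$,
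and \eqref{eq:AS} gives $k''w\subset\wp(k'')$. As $\wp(k'')\ne k''$, we have $w=0$.
\end{proof}

Each coordinate $t_i$ of $X$ is fixed by $\Pi_X$, so $\theta(t_i)\in K_Y^{\perf}$. At least
one of these elements is non-constant. We now choose $\tau$ in its class so that all
$\theta(t_i)$ lie in $K_Y$, but not all of them are $p$-th powers. They are admissible, so
they lie in $\cO(Y)$ by Lemma~\ref{lem:adm}.

\begin{proposition}
\label{prop:morphism}
There is a $\tau$-linear ring homomorphism $f^*:R_X\to R_Y$ with $f^*(t_i)=\theta(t_i)$.
It maps $\cO(X)$ into $\cO(Y)$, and it agrees with $\theta$ on $R_X(s)$ whenever
$s+\delta_X-1\le r$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:add}, $\theta$ is $\tau$-linear on $R_X(2r)$. We show that
\begin{equation}
\label{eq:mult}
\theta(ab)=\theta(a)\theta(b)\qquad\text{if }a,\ b,\ ab\in R_X(r).
\end{equation}
Put $m=1$ if $p$ is odd and $m=2$ if $p=2$. Then $m+1$ is prime to $p$. By Vandermonde's
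determinant there are $\beta_i,\gamma_i\in\kb_X$ with
$$
\sum_i\beta_i(x+\gamma_iy)^{m+1}=x^my
$$
as polynomials in $x,y$. Substitute $x=a$ and $y=b^m$. The elements $a+\gamma_ib^m$ and
$(ab)^m$ lie in $R_X(2r)$, and $2r(m+1)\le n_X$. Hence Lemma~\ref{lem:add}~(ii) applies to
this relation. Using the linearity of $\theta$ and its multiplicativity on each pencil, we
obtain
$$
\theta(ab)^m
=\sum_i\tau(\beta_i)\bigl(\theta(a)+\tau(\gamma_i)\theta(b)^m\bigr)^{m+1}
=\theta(a)^m\theta(b)^m.
$$
The $m$-th power map is injective, so \eqref{eq:mult} follows.

Consequently $\theta(P(t))=P^\tau(\theta(t))$ for every polynomial $P$ of degree at most
$r$, where $P^\tau$ is obtained by applying $\tau$ to the coefficients. As $r\ge\delta_X$,
Lemma~\ref{lem:eq}~(i) shows that the point $(\theta(t_i))$ lies on the $\tau$-conjugate of
$X_{\kb}$. This gives $f^*$. It maps $\cO(X)$ into $\cO(Y)$ because $\tau(k_X)=k_Y$.

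Finally, let $w\in R_X(s)$, and write $Qw=P$ as in Lemma~\ref{lem:eq}~(ii). By
\eqref{eq:mult},
$$
\theta(Q)\theta(w)=\theta(P)=f^*(P)=\theta(Q)f^*(w).
$$
We have $\theta(Q)\ne0$, since $\theta$ is a field embedding on each pencil. Hence
$\theta(w)=f^*(w)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{thm:main}
Let $X$ and $Y$ be embedded varieties, and let $n_X\ge20\delta_X^2$ and
$n_Y\ge20\delta_Y^2$. If $\pi_1(X,n_X)\simeq\pi_1(Y,n_Y)$, then $X\simeq Y$ as schemes.
\end{theorem}

\begin{proof}
Choose an isomorphism $\alpha:\Pi_Y\to\Pi_X$. Let $\tau,\theta,f^*$ be the maps attached to
$\alpha$, and $\tau',\theta',f'^*$ those attached to $\alpha^{-1}$. Let $W\subset R_Y$ be
the image under $f^*$ of the polynomials of degree at most $1$. Define $W'\subset R_X$ in
the same way from $f'^*$. Put $a=\deg W$ and $a'=\deg W'$.

First we bound $a$ and $a'$. Choose $i\in\{n_X-1,n_X\}$ prime to $p$. For a polynomial $g$
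of degree at most $1$ on $X$, the element $g^i$ is admissible, and hence so is
$f^*(g)^i=\theta(g^i)$. By the choice of $\tau$, some element of $W$ is not a $p$-th power.
We have $i-1\ge\frac9{10}n_X$ and
$n_Y\delta_Y+\delta_Y^2\le\frac{21}{20}n_Y\delta_Y$. Lemma~\ref{lem:degree}~(ii) and
symmetry give
\begin{equation}
\label{eq:degrees}
1\le a\le\frac76\cdot\frac{n_Y\delta_Y}{n_X},\qquad
1\le a'\le\frac76\cdot\frac{n_X\delta_X}{n_Y}.
\end{equation}

Secondly, we show that the two composites are powers of Frobenius. We claim that
$n_Y\ge17\delta_X$. This is clear if $\delta_Y\ge\delta_X$. Otherwise it follows from
$n_Y\delta_Y\ge\frac67n_X\ge17\delta_X^2$, where the first inequality comes from
\eqref{eq:degrees}. Therefore
$$
a'+\delta_X\le\frac{n_X}{14}+\frac{n_X}{20}<\frac{n_X}{6}.
$$
By Lemma~\ref{lem:degree}~(i) and Proposition~\ref{prop:morphism}, we have
$W'\subset R_X(a')$ and $f^*=\theta$ on $W'$.

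Let $t$ be a non-constant coordinate of $Y$, and $L$ the pencil of $X$ which corresponds to
$L_t$. The element $f'^*(t)=\theta'(t)$ is non-constant and lies in $L$. On $L_t$ the map
$\theta'$ is a twist of $\theta_L^{-1}$, and on $L$ the map $\theta$ is a twist of
$\theta_L$. Hence there is an integer $j$ with
$$
f^*f'^*(t)=t^{p^j},\qquad\tau\tau'=F^j\ \text{ on }\kb_Y.
$$
The second equality shows that $j$ does not depend on $t$. Thus $f^*f'^*=F^j$ on $R_Y$. As
$R_Y$ is not perfect, $j\ge0$. By symmetry $f'^*f^*$ is a power of Frobenius on $R_X$, and
restriction to the constants shows that it is $F^j$ as well. In particular, $X$ and $Y$
have the same dimension $d$, and $f:Y\to X$ is dominant, of some degree $e$.

It remains to prove $j=0$. Identify $\kb_X$ and $\kb_Y$ by $\tau$. Take a projective model
$Z'$ of $X_{\kb}$ over $\Xb_{\kb}$ on which $W'$ has no base points. Take a projective
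model $Z$ of $Y_{\kb}$ over $\overline{Y}_{\kb}$ which maps to $Z'$ through $f$. Let $H_X$
and $H_Y$ denote the pull-backs to $Z$ of the two hyperplane classes. The system $W$ has
class $H_X$. The system $f^*W'$ consists of the $p^j$-th powers of the polynomials of
degree at most $1$ on $Y$, so it has class $p^jH_Y$. The projection formula gives
$$
H_Y^d=\delta_Y,\qquad H_X\cdot H_Y^{d-1}=a,\qquad
H_X^d=e\delta_X,\qquad p^jH_Y\cdot H_X^{d-1}=ea'.
$$
Both classes are nef. The Khovanskii--Teissier inequalities, which hold in any
characteristic (\cite{Laz}, Sect.~1.6.A), imply
$$
(H_X\cdot H_Y^{d-1})(H_Y\cdot H_X^{d-1})\ge(H_X^d)(H_Y^d).
$$
Together with \eqref{eq:degrees}, this yields
$$
p^j\le\frac{aa'}{\delta_X\delta_Y}\le\frac{49}{36}<2.
$$
Hence $j=0$, and $f$ and $f'$ are inverse to each other.
\end{proof}

\begin{remark}
The isomorphism $f$ is constructed from $\alpha$ and is compatible with it on the pencils
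of the coordinate functions. We do not prove that $f$ induces $\alpha$ on the whole group.
We also make no claim that the bound $20\delta^2$ is optimal.
\end{remark}

\section{Application to finite Galois groups}
\label{sec:finite}

We combine Theorem~\ref{thm:main} with the following Hermite--Minkowski theorem. Its proof
rests on Deligne's finiteness theorem \cite{EK}.

\begin{theorem}[Hiranouchi \cite{Hir}]
\label{thm:small}
Let $X$ be a connected smooth variety over a finite field, $\Xb$ a normal compactification,
and $D$ an effective Cartier divisor supported on $\Xb\smallsetminus X$. In each degree,
there are only finitely many \'etale coverings of $X$ whose ramification on every curve is
bounded by the pull-back of $D$.
\end{theorem}

Taking $D=(n+1)H$, we see that $\pi_1(X,n)$ is small. A small profinite group is isomorphic
to every profinite group with the same finite quotients (\cite{FJ}, Prop.~16.10.7). To pass
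from all finite quotients to finitely many, we need one more finiteness statement.

We call a pair $(X,n)$ \emph{large} if $X$ is an embedded variety and $n\ge20\delta_X^2$.
Replacing $\bA^N$ by the affine span of $X$ changes neither $\delta_X$ nor $\pi_1(X,n)$. So
we may assume that $1,t_1,\dots,t_N$ are linearly independent on $X$.

\begin{lemma}
\label{lem:bounded}
For a prime $p$ and an integer $b$, there are only finitely many isomorphism classes of
large pairs $(X,n)$ of characteristic $p$, spanning their ambient spaces, such that
$\dim_{\bF_p}\Hom(\pi_1(X,n),\bF_p)\le b$.
\end{lemma}

\begin{proof}
A general linear form has polar divisor exactly $H$. Multiplication by it therefore embeds
$R(s)/R(s-1)$ into $R(s+1)/R(s)$. So all these quotients, for $s\ge1$, have dimension at
least $\dim R(1)/R(0)\ge N$.

Put $A(s)=H^0(\Xb,\cO(sH))$, a $k$-form of $R(s)$. Artin--Schreier theory gives an additive
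map $A(n)\to\Hom(\pi_1(X,n),\bF_p)$. Its kernel is contained in
$\wp(A(\lceil n/2\rceil))$. Hence
$$
b\ge[k:\bF_p]\cdot N\cdot\lfloor n/2\rfloor.
$$
This bounds $k$, $N$ and $n$, and therefore also $\delta_X$. By Lemma~\ref{lem:eq}~(i), $X$
is determined by the space of polynomials over $k$ of degree at most $\delta_X$ which
vanish on it. There are finitely many such spaces.
\end{proof}

\begin{theorem}
\label{thm:finite}
Let $(X,n_X)$ be a large pair of characteristic $p$.

\noindent
{\rm(i)} If $(Y,n_Y)$ is a large pair such that $\pi_1(X,n_X)$ and $\pi_1(Y,n_Y)$ have the
same finite quotients, then $X\simeq Y$.

\noindent
{\rm(ii)} There is an integer $B$, depending only on $(X,n_X)$, with the following property.
If $(Y,n_Y)$ is a large pair of characteristic $p$ and the two groups have the same
quotients of order at most $B$, then $X\simeq Y$.
\end{theorem}

\begin{proof}
(i) Since $\pi_1(X,n_X)$ is small, the two groups are isomorphic. Theorem~\ref{thm:main}
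applies.

(ii) The number $b=\dim\Hom(\pi_1(X,n_X),\bF_p)$ is finite by smallness. Take
$B\ge p^{b+1}$. Then $(\bZ/p\bZ)^{b+1}$ is not a quotient of $\pi_1(Y,n_Y)$, so $(Y,n_Y)$
belongs to the finite set of Lemma~\ref{lem:bounded}. For each member of this set with
$Y\not\simeq X$, part (i) provides a finite group which is a quotient of exactly one of the
two fundamental groups. It is enough to take $B$ larger than the orders of these finitely
many groups.
\end{proof}

\begin{remark}
Let $G_B(X,n)$ be the quotient of $\pi_1(X,n)$ by the intersection of its open normal
subgroups of index at most $B$. It is finite by Theorem~\ref{thm:small}. For $B$ as in (ii),
the single finite group $G_B(X,n_X)$ determines $X$ among all large pairs of characteristic
$p$. The proof gives no explicit value of $B$.
\end{remark}

\end{document}
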